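# Bayes-Optimal Inference for Graph-Based Iterations: a Replica Formula with Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graph-based iterations combine Gaussian matrices and coordinatewise non-linearities along the edges of a graph. We study the corresponding inverse problem. An arbitrary iteration of this kind generates the data, and a statistician who sees its noisy outputs and its matrices, possibly spiked by the iterates, wants to recover the hidden variables. The graph may have cycles, and a matrix may be used many times together with its transpose. We prove that the limiting free energy of every such problem is the maximum of one explicit potential over the fixed points of a finite-dimensional state evolution. This determines the Bayes-optimal error. We also give an approximate message passing algorithm that is optimal among first-order methods and reaches the least fixed point. The order parameter includes a response block produced by feedback. The proof requires neither convexity nor a layered structure.

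## 1 Introduction

Approximate message passing (AMP) plays two roles in high-dimensional inference. It is an algorithm, whose iterates are described by a low-dimensional recursion called state evolution (SE). It is also a guide to what any estimator can achieve: in the models that have been solved, the Bayes-optimal error is given by the SE fixed point that maximizes a replica-symmetric potential.

The first role is understood in great generality. Gerbelot and Berthier [GB23] attach an AMP iteration to any finite graph and prove its SE, and Yang [Yan20] treats arbitrary programs of matrix products and non-linearities. The second role has been established one family of models at a time. In their conclusion, the authors of [GB23] ask which statistical problems correspond to their iterations, particularly on graphs with loops. We give an answer that covers both statistical and algorithmic limits.

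**Contributions.** We consider data generated by an arbitrary iteration with separable non-linearities on an arbitrary graph.

- Theorem 1 gives the limiting free energy and minimum mean-square error (MMSE) of all these problems by a single formula.
- Theorem 2 gives the optimal first-order method for each of them. Both theorems involve the same SE map, so the gap between them is a finite-dimensional computation.
- A polynomial of a Gaussian matrix is itself an iteration with feedback. Corollary 3 uses this to treat a large class of rotationally invariant matrices.

The main difficulty is feedback. Once a matrix and its transpose both act, a hidden vector depends on the matrix that multiplies it, and there is no last layer to remove. The potential is also a saddle, so the usual interpolation bounds have no sign. We obtain the lower bound on the free energy from an entropic change of variables between side information and a solution of the Thouless–Anderson–Palmer (TAP) equations.

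**Related work.** Replica formulas are proved for spiked matrices [LM19], finite-rank tensors [CMX22], generalized linear models [BKM+19], two-layer networks [GML+18] and spikes with a one-layer generative prior [ALM+20]. The closest result is that of Chen and Xia [CX21] for feed-forward networks of any depth. Their proof is an induction on layers and uses the independence of the matrices. For trees of matrices, [Ree17, BAKZ20] give heuristic formulas. Bachschmid-Romano and Opper [BO14] compute the optimal error for hidden units in a recurrent network by the replica method, for independent couplings only. For rotationally invariant regression, proofs are available for products involving Gaussian matrices [BMMK18] and at high temperature [LFSW24]. We know of no earlier formula for general iterations with feedback.

Several of our tools are borrowed. The upper bound follows the Aizenman–Sims–Starr scheme [ASS03], used for inference in [LM19]. The lower bound builds a TAP solution by Bolthausen's iteration [Bol14]. Its determinant cancellation is the one familiar from Kac–Rice counts of TAP solutions [FMM21]. Ascent of a potential along a monotone recursion is standard in spatial coupling [YJNP14]. The proof of Theorem 2 adapts [CMW20, MW24].

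**Outline of the paper.** Section 2 defines the problems, Section 3 states the results, Section 4 gives applications and Section 5 lists open questions. The proofs are in the appendices.

**Notations.** $\mathrm{GOE}(N)$ is the law of a symmetric Gaussian matrix with variance $1/N$ off the diagonal and $2/N$ on it. The density of $\mathbf N(0,S)$ is $\mathsf N_S$, and $h$ is differential entropy. The rows $X_i$ of a matrix $\mathbf X$ are viewed as column vectors. Both Euclidean and Frobenius norms are written $|\cdot|$, and $\|\cdot\|$ is the operator norm. We split $a\in\mathbb R^{2q}$ as $(a',a'')$. A $2q\times2q$ matrix $Q$ has $q\times q$ blocks $Q_{ab}$ and first block column $Q_{\cdot1}$. Constants $c$ do not depend on $N$.

## 2 Graph-based inference problems

Each site $i\le N$ carries a variable $u_i\in\mathbb R^d$. One coordinate of $u_i$ is a *label* in a finite set $V$. Let $\mathbf A\sim \mathrm{GOE}(N)$.

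**Iteration.** For $t=1,\dots,q$, define
$$
x^t_i=f_t(u_i,z^1_i,\dots,z_i^{t-1}),\qquad \mathbf z^t=\mathbf A\mathbf x^t+\sigma\boldsymbol\xi^t. \tag{1}
$$
Collect the iterates in $\mathbf X,\mathbf Z\in\mathbb R^{N\times q}$.

**Data.** Fix a symmetric $q\times q$ matrix $\Lambda$, possibly zero. The statistician sees the labels and
$$
y_i=g(u_i,Z_i)+w_i\in\mathbb R^p,\qquad \hat{\mathbf A}=\mathbf A+\tfrac1N\mathbf X\Lambda\mathbf X^\top. \tag{2}
$$
We regard the label as a component of $y_i$, and $|y_i|$ is the norm of the other components. Let $\gamma$ be the product of the law of a label and $\mathbf N(0,I_p)$. The *free energy* is the expected log-evidence
$$
F_N=\frac1N\,\mathrm{KL}\big(\mathrm{Law}(\mathbf Y,\hat{\mathbf A})\,\big\|\,\gamma^{\otimes N}\otimes \mathrm{GOE}(N)\big).
$$
For $\Lambda=0$, the mutual information per site between $(\mathbf u,\mathbf Z)$ and $\mathbf Y$, given $\mathbf A$ and the labels, is $\frac12\mathbb E|g(u_1,Z_1)|^2-F_N$.

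**Graphs.** One matrix suffices for every graph on $V$, by an embedding like that of [GB23]. The sites with label $v$ form the vertex $v$, and the matrix of an edge $(v,w)$ is the corresponding block of $\mathbf A$. To multiply by this block, take $\mathbf x^t$ to vanish outside $v$ and read $\mathbf z^t$ on $w$. Unused blocks are independent noise, so revealing them changes nothing. Hence (1) contains loops, cycles, transposes, memory and variables with finitely many columns.

## 3 Free energy of graph-based inference problems

### 3.1 Main theorems

**Assumptions.**

**(A1)** The $u_i$ are i.i.d. with finite second moment. The entries of $\boldsymbol\xi^t$ and $w_i$ are standard Gaussian. These variables and $\mathbf A$ are independent, and $\sigma>0$.

**(A2)** The functions $f_t$ and $g$ are bounded, Lipschitz, and $C^1$ in $z$.

The SE of (1) describes a typical site by
$$
X^t=f_t(U,Z^1,\dots,Z^{t-1}),\qquad Z=H+\Theta X,\qquad H=G+\sigma\xi,\qquad Y=g(U,Z)+w. \tag{3}
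$$
Here $G\sim\mathbf N(0,C)$ is independent of $(U,\xi,w)$, with $C=\mathbb E XX^\top$ and $\Theta=\sigma^{-1}\mathbb E X\xi^\top$. The matrix $\Theta$ is strictly lower triangular, so (3) is a recursive definition. Set
$$
S=C+\sigma^2I,\qquad J=\begin{pmatrix}\Lambda&I\\ I&0\end{pmatrix},\qquad e=\begin{pmatrix}\Lambda X\\X\end{pmatrix}.
$$

**Definition (single-site channel).** Let $\mathcal Q$ be the set of $2q\times 2q$ matrices $Q\succeq0$ with $Q_{11}\prec S$. For $Q\in\mathcal Q$, take $\Gamma\sim\mathbf N(0,Q)$, and let $H-\Gamma'\sim\mathbf N(0,S-Q_{11})$ be independent of $\Gamma$. Generate $(X,Z,Y)$ from $H$ and independent $(U,w)$ by (3). The channel outputs $Y$ and
$$
\omega=\Gamma+Qe.
$$
Let $P_Q$ be the law of $(Y,\omega)$. With $\Xi_Q=(S-Q_{11})^{-1}(H-\Gamma')$, define
$$
m_Q(Y,\omega)=\mathbb E\left[\begin{pmatrix}X\\ \Xi_Q\end{pmatrix}\,\middle|\,Y,\omega\right],\qquad \mathcal T(Q)=\mathbb E\,m_Qm_Q^\top,
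$$
$$
\psi(Q)=\mathrm{KL}\big(P_Q\,\|\,\gamma\otimes\mathbf N(0,Q)\big),\qquad \Phi(Q)=\psi(Q)-\tfrac14\operatorname{Tr}(JQJQ).
$$
For a function $\phi(U,Z)$, let $\mathrm{mmse}_Q(\phi)=\mathbb E|\phi-\mathbb E[\phi\mid Y,\omega]|^2$.

**Theorem 1.** *Assume (A1)–(A2).*

*(a) The free energy converges:*
$$
\lim_{N\to\infty}F_N=\Phi^*:=\max\{\Phi(Q):\ Q\in\mathcal Q,\ Q=\mathcal T(Q)\}.
$$

*(b) Let $g=(g_0,\sqrt s\,\phi)$. For all but countably many $s>0$, and for every maximizer $Q$ in (a),*
$$
\frac1N\sum_{i}\mathbb E\big|\phi(u_i,Z_i)-\mathbb E[\phi(u_i,Z_i)\mid \mathbf Y,\hat{\mathbf A}]\big|^2\longrightarrow\mathrm{mmse}_Q(\phi).
$$

A *first-order method* proceeds in rounds, each multiplying $\hat{\mathbf A}$ by finitely many vectors. The $i$-th entry of each vector, and of the final estimate, is a fixed Lipschitz $C^1$ function of $y_i$, of a Gaussian seed at site $i$, and of the $i$-th entries of earlier products.

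**Theorem 2.** *Assume (A1)–(A2), and let $Q_0=0$, $Q_{k+1}=\mathcal T(Q_k)$. For every Lipschitz target $\phi(u_i,Z_i)$, the infimum of the limiting mean-square error over first-order methods with $k$ rounds is $\mathrm{mmse}_{Q_k}(\phi)$. It is approached by smooth truncations of the AMP iteration*
$$
\mathbf R^{k+1}=\hat{\mathbf A}\mathbf m^k-\mathbf m^{k-1}b_k^\top,\qquad m^k_i=m_{Q_k}(y_i,R_i^k),\qquad b_k=\mathbb E\,\nabla_\omega m_{Q_k}, \tag{4}
$$
*started from $\mathbf R^0=\mathbf m^{-1}=0$. The sequence $Q_k$ increases to the least fixed point of $\mathcal T$.*

In the setting of Theorem 1(b), AMP is therefore Bayes-optimal whenever the least fixed point is a maximizer, and in particular when the fixed point is unique.

### 3.2 Strategy of the proof

For the lower bound (Appendix B), take any fixed point. A little side information $\boldsymbol\zeta$ lets us move to a strictly stable fixed point without losing potential. Using the hidden variables, we then construct an approximate solution $\mathbf R$ of
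$$
\boldsymbol\zeta=\mathbf R-\hat{\mathbf A}\,\mathbf m(\mathbf R)+\mathbf m(\mathbf R)b^\top .
$$
We bound the entropy of $\boldsymbol\zeta$ by that of $\mathbf R$ plus a log-determinant. The log-determinant cancels the contribution of the Onsager term, leaving $\Phi$.

For the upper bound (Appendix C), we reveal the sites one at a time while adding noise to the revealed part of the matrix. Each step contributes at most the value of the potential at a fixed point.

### 3.3 Useful extensions

**Corollary 3.** *Let $\Lambda=0$. Allow $\sigma=0$ and arbitrary Lipschitz $f_t,g$. In each step, allow $\mathbf A$ to be replaced by $\varphi_t(\mathbf A_t)$, where $\varphi_t$ is bounded and continuous and $\mathbf A_t$ is $\mathbf A$ with a symmetric set of blocks put to zero. Then the mutual information per site converges. Its limit is the limit of the values given by Theorem 1 along approximating iterations that satisfy (A1)–(A2).*

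Consider an orthogonally invariant matrix whose ordered eigenvalues converge uniformly to the quantiles of a law with compact connected support. It can be coupled to be within $o(1)$ in operator norm of a continuous function of a GOE matrix. Such matrices may therefore be placed on the loops of any graph. Odd functions $\varphi_t$ act in the same way on the singular values of the other edges.

## 4 Applications to inference problems

### 4.1 Generalized linear models

Take two vertices and $q=1$, with the signal on the first vertex and the output on the second. The two components of $m_Q$ vanish on opposite labels, so fixed points are diagonal. The potential becomes
$$
\psi_{\rm prior}(Q_{22})+\psi_{\rm out}(Q_{11})-\tfrac12Q_{11}Q_{22},
$$
as in [BKM+19]. A line graph gives the networks of [CX21]. Theorem 1 also allows skip connections, and decoders that use the transposed weights of the encoder.

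### 4.2 Spiked matrices

Let $\mathbf x^q$ be the output of a generative network, living on a vertex whose loop is otherwise unused. Let $\Lambda_{qq}$ be the only non-zero entry of $\Lambda$. This is the model of [ALM+20], for an arbitrary architecture with noisy layers. The spike may also lie on a matrix that generated it, as happens when one observes weights after a low-rank update built from forward and backward passes.

### 4.3 Recurrent networks with symmetric couplings

Take one vertex, $\mathbf x^1=\tanh(\mathbf u)$ and $\mathbf x^{t+1}=\tanh(\mathbf A\mathbf x^t+\sigma\boldsymbol\xi^t)$. Observe some units or some times in noise. Theorem 1 gives the information carried by these observations, and (4) is the optimal first-order smoother. Here $\Theta\neq0$, and the block $Q_{12}$ of the order parameter enters the formula.

### 4.4 A check of the response block

The following Gaussian example has unbounded functions, but both sides can be computed directly. Let $\mathbf y=(\mathbf A+aI)\mathbf x+s\mathbf w$ with $\mathbf x\sim\mathbf N(0,I)$. Write $(Q_{11},Q_{12},Q_{22})=(\mu,\vartheta,r)$. The formula predicts that $h(\mathbf y\mid\mathbf A)/N-\frac12\log 2\pi \mathrm e$ tends to the stationary value of
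$$
\tfrac12\log\big[(1+r)(1+s^2-\mu)+(a-\vartheta)^2\big]-\tfrac12r(1-\mu)+\tfrac12\vartheta^2 .
$$
At the stationary point, $\mathsf g=\vartheta-\mathrm isr$ satisfies $\mathsf g+1/\mathsf g=a+\mathrm is$, and the value is $\operatorname{Re}(\mathsf g^2/2-\log\mathsf g)$. This is the logarithmic potential of the semicircle law at $a+\mathrm is$, which is the correct answer. The entry $\vartheta$ is non-zero whenever $a\ne0$.

## 5 Perspectives

**Non-separable functions.** The SE of [GB23] allows non-separable non-linearities. Our upper bound adds one site at a time and does not cover them.

**Noiseless limits.** Corollary 3 gives the answer as a limit of finite-dimensional formulas, and only for $\Lambda=0$. We have not reduced it to a closed form in terms of $R$-transforms.

**Stronger algorithms.** Theorem 2 concerns first-order methods. For spiked Wigner matrices, AMP is now known to be optimal among polynomials of degree $o(N)$ [FJSW26]. Whether this holds for (1)–(2) is open.

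## A State evolution and the single-site channel

### A.1 State evolution

We use the following known result. It follows from [JM13, BMN20, GB23] after rewriting the iteration in AMP form as in [CMW20]; see also [Yan20].

**Proposition (state evolution).** *Let the $s_i$ be i.i.d. with finite second moment, independent of $\mathbf A$. For finitely many $j$, let $r^j_i=\varphi_j(s_i,a_i^1,\dots,a_i^{j-1})$ and $\mathbf a^j=\mathbf A\mathbf r^j$, with $\varphi_j$ Lipschitz and $C^1$ in $a$. Then the empirical law of $(s_i,a_i)$ converges in probability, in the Wasserstein distance $W_2$, to the law of $(s,a)$, where*
$$
a^j=G[r^j]+\sum_{l<j}\mathbb E\Big[\frac{\partial r^j}{\partial G[r^l]}\Big]r^l.
$$
*The $G[r^j]$ are centered jointly Gaussian, independent of $s$, with covariances $\mathbb E r^jr^l$.*

Put $\Xi=\xi/\sigma$, $W=(X,\Xi)$ and $\Sigma=\mathbb EWW^\top$, and define $W_i$ likewise. Continue (1) with products $\hat{\mathbf A}\mathbf r^j$, where $r^j$ depends on $G=G[X]$ and $\xi$ only through $G+\sigma\xi$. Integration by parts gives $\mathbb E[\partial r^j/\partial G]=\mathbb E[r^j\Xi^\top]$. The spike contributes $\mathbb E[r^jX^\top]\Lambda X$. Hence a typical entry of $\hat{\mathbf A}\mathbf r^j$ is
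$$
G[r^j]+\mathbb E[r^jW^\top]\,e+\sum_{l<j}\mathbb E\Big[\frac{\partial r^j}{\partial G[r^l]}\Big]r^l. \tag{5}
$$

### A.2 The single-site channel

Let $p(y\mid u,z)$ be the density of $y_i$ with respect to $\gamma$. For fixed $u$, the map $z\mapsto z-\Theta X(u,z)$ is triangular with unit Jacobian. So the density of $P_Q$ with respect to $\gamma\otimes\mathbf N(0,Q)$ is
$$
\mathcal Z_Q(y,\omega)=\int P_U(du)\,dz\;p(y\mid u,z)\,\mathsf N_{S-Q_{11}}\big(z-\Theta X-(\omega-Qe)'\big)\exp\big(e^\top\omega-\tfrac12e^\top Qe\big). \tag{6}
$$
Differentiating gives $\nabla_\omega\log\mathcal Z_Q=Jm_Q$. Since $X$ and $g$ are bounded, $\log\mathcal Z_Q$ grows at most linearly, and its derivatives grow at most polynomially. These bounds are locally uniform in $Q$. Thus $\psi$ and $\mathcal T$ are continuous on $\mathcal Q$ and $C^1$ in its interior.

Suppose $H=H_0+\sigma_0\xi_0$, with $\xi_0$ standard Gaussian and independent of $(H_0,\Gamma,U,w)$. Gaussian regression gives
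$$
\mathbb E[\xi_0/\sigma_0\mid H,\Gamma,U,w]=\Xi_Q. \tag{7}
$$
So $\xi_0/\sigma_0$ may replace $\Xi_Q$ in the definition of $m_Q$.

**Lemma 1.** *Let $D=\nabla_\omega m_Q$ and $\mathcal L_Q(B)=\mathbb E[DBD^\top]$. For $B\succeq0$,*
$$
d\mathcal T(Q)[B]=\mathcal L_Q(B),\qquad d\Phi(Q)[B]=\tfrac12\operatorname{Tr}\big(J(\mathcal T(Q)-Q)JB\big).
$$
*In particular $\mathcal T$ is increasing. If $Q\preceq \tilde Q$, the channel $Q$ is a degradation of the channel $\tilde Q$.*

*Proof.* A Gaussian shift shows that
$$
\mathcal Z_Q(y,\omega)=\mathbb E\,\mathcal Z_{\tilde Q}(y,\omega+\chi),\qquad \chi\sim\mathbf N(0,\tilde Q-Q). \tag{8}
$$
The same identity holds for the integrand of (6) at fixed $(u,z)$, which proves the degradation statement.

Let $\omega_s$ be a centered Gaussian process with independent increments and covariance $Q+sB$. By (8), $\mathcal Z_{Q+sB}(y,\omega_s)$ and its gradient are martingales. Put $v=\nabla\log\mathcal Z$. By Itô's formula, $\mathcal Z\log\mathcal Z$ has drift $\frac12\mathcal Z\,v^\top Bv$. Under the law tilted by $\mathcal Z$, the process $v$ is a martingale with quadratic variation $(\nabla v)B(\nabla v)^\top ds$. Substitute $v=Jm$. ∎

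**Lemma 2.** *Let $0\le\eta<\sigma^2$ and $\Phi_\eta(Q)=\Phi(Q)+\frac\eta2\operatorname{Tr}(J^2Q)$. Let $Q\in\mathcal Q$, and suppose $\mathcal T(Q)+\eta I\succeq Q$ or $\mathcal T(Q)+\eta I\preceq Q$. Then the iterates of $\mathcal T+\eta I$ from $Q$ converge monotonically to a fixed point $\tilde Q$ with $\Phi_\eta(\tilde Q)\ge\Phi_\eta(Q)$.*

*Proof.* We have $\mathcal T(Q)_{11}\preceq C$ and $\mathcal T(Q)_{22}\preceq(S-Q_{11})^{-1}$. So the iterates stay in a compact subset of $\mathcal Q$, and they are monotone by Lemma 1.

In the increasing case, let $P$ lie on the segment between consecutive iterates $Q^j\preceq Q^{j+1}$. Then $\mathcal T(P)+\eta I\succeq Q^{j+1}\succeq P$. The derivative of $\Phi_\eta$ along the segment is
$$
\tfrac12\operatorname{Tr}\big(J(\mathcal T(P)+\eta I-P)J(Q^{j+1}-Q^j)\big)\ge0 .
$$
In the decreasing case both factors change sign. ∎

The same bounds show that the set of fixed points of $\mathcal T$ is compact. Iterating from $0$ produces the least one.

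### A.3 Proof of Theorem 2

The last sum in (5) is known to the algorithm. After $k$ rounds, its information at a typical site therefore consists of $Y$, its seed, and the variables $G[r]+\mathbb E[rW^\top]e$, for $r$ in the span $\mathcal R_k$ of the multiplied variables.

Let $\bar W$ be the $L^2$ projection of $W$ on $\mathcal R_k$, and let $Q^{(k)}=\mathbb E\bar W\bar W^\top$. The coordinates of $\bar W$ produce the channel $Q^{(k)}$, with $\Gamma=G[\bar W]$. An element of $\mathcal R_k$ orthogonal to $\bar W$ is orthogonal to $W$, so it produces independent noise. The error is thus at least $\mathrm{mmse}_{Q^{(k)}}(\phi)$.

The elements of $\mathcal R_{k+1}$ are functions of this information. By (7), $Q^{(k+1)}\preceq\mathcal T(Q^{(k)})$. Hence $Q^{(k)}\preceq Q_k$, and the lower bound follows from Lemma 1.

Conversely, (5) and (7) show inductively that the SE of (4) gives $(Y,R^k)\sim P_{Q_k}$. Multiply each $m_{Q_k}$ and the final estimator by a smooth cutoff at radius $L$, and use the matching Onsager coefficients. The Proposition then applies. As $L\to\infty$, its predictions converge to the untruncated ones by dominated convergence. ∎

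## B Proof of the lower bound in Theorem 1

Fix $Q_*=\mathcal T(Q_*)$. We prove that $\liminf F_N\ge\Phi(Q_*)$.

### B.1 A stable fixed point

For small $\eta>0$, let $Q(\eta)$ be the limit of the iterates of $\mathcal T+\eta I$ from $Q_*$. It increases with $\eta$, so it is differentiable at almost every $\eta$. Fix such an $\eta$ and write
$$
Q=Q(\eta),\qquad T=\mathcal T(Q)=Q-\eta I,\qquad m=m_Q,\qquad b=\mathbb E D,\qquad\mathcal L=\mathcal L_Q .
$$
By Lemma 2, $\Phi(Q)\ge\Phi(Q_*)-c\eta$. Differentiating the fixed-point equation gives $\dot Q=I+\mathcal L(\dot Q)$. Therefore $\dot Q\succeq I$ and $\mathcal L(\dot Q)\preceq(1-\|\dot Q\|^{-1})\dot Q$. Since $\mathcal L$ preserves the positive cone, its spectral radius is less than one.

Split the noise as $\sigma\xi_i=\Gamma_{\eta,i}'+\sigma_0\xi_{0,i}$. Here $\Gamma_{\eta,i}\sim\mathbf N(0,\eta I_{2q})$ is independent of the standard Gaussian vector $\xi_{0,i}$, and $\sigma_0^2=\sigma^2-\eta$. Reveal in addition
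$$
\zeta_i=\Gamma_{\eta,i}+\eta e_i,\qquad e_i=(\Lambda X_i,X_i).
$$
Let $F_N^\eta$ be the resulting free energy, with reference law $\mathbf N(0,\eta I)$ for $\zeta_i$. Given all the original variables, the $\zeta_i$ are independent Gaussians whose relative entropies to this reference are at most $c\eta(1+|\xi_i|^2)$. Hence
$$
F_N\ge F_N^\eta-c\eta. \tag{9}
$$
It remains to prove that $\liminf F_N^\eta\ge\Phi(Q)$.

### B.2 An approximate solution of the TAP equations

The construction below uses the hidden variables. Let $\Pi=T_{\cdot1}C^+$, where $C^+$ is the pseudo-inverse. Since $T_{\cdot1}=\mathbb E\,mX^\top$, we have $P:=T-\Pi C\Pi^\top\succeq0$. Put $G_i=(\mathbf A\mathbf X)_i-\Theta X_i$, take fresh $\hat G^{-1}_i\sim\mathbf N(0,P)$, and define
$$
R_i^0=\Pi G_i+\hat G_i^{-1}+Te_i+\zeta_i,\qquad m_i^{-1}=\Pi X_i,
$$
$$
m_i^k=m(y_i,R_i^k),\qquad \mathbf R^{k+1}=\hat{\mathbf A}\mathbf m^k-\mathbf m^{k-1}b^\top+\boldsymbol\zeta. \tag{10}
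$$

**Lemma 3.** *In the SE of (10), $(Y,R^k)\sim P_Q$ for every $k$, and $\mathbb E|R^{k+1}-R^k|^2\to0$.*

*Proof.* Apply (5) with $\xi_0/\sigma_0$ in place of $\Xi$. For $k=0$, the direct dependence of $R^0$ on $G$ produces the Onsager term $b\Pi X=bm^{-1}$. If $R^k$ is an output of the channel $Q$, then (7) gives
$$
R^{k+1}=G[m^k]+\Gamma_\eta+Qe .
$$
The Gaussian part has covariance $Q$, has covariance $Q_{\cdot1}$ with $H$, and is independent of $\xi_0$. The same is true for $R^0$. This proves the first claim.

Write $G[m^k]=\Pi G+\hat G^k$. The $\hat G^k$ have covariance $P$ and are independent of $(G,U,\xi_0,\Gamma_\eta,w)$. Let $K_k=\mathbb E\,\hat G^k(\hat G^{k-1})^\top$, so that $K_0=0$.

Suppose $0\preceq K_k\preceq P$. Then $\hat G^k$ and $\hat G^{k-1}$ consist of a common part with covariance $K_k$ and independent parts with covariance $P-K_k$. Let $\bar m$ be the average of $m^k$ over its independent part. We get
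$$
K_{k+1}=\mathbb E\,\bar m\bar m^\top-\Pi C\Pi^\top .
$$
This is positive semidefinite because $\mathbb E\,\bar mX^\top=T_{\cdot1}$. The Gaussian Poincaré inequality gives
$$
0\preceq P-K_{k+1}=\mathbb E(m^k-\bar m)(m^k-\bar m)^\top\preceq\mathcal L(P-K_k).
$$
Thus $\mathbb E|R^{k+1}-R^k|^2=2\operatorname{Tr}(P-K_k)\to0$. ∎

From now on, $m$ is multiplied by a smooth cutoff at radius $L$, both in (10) and below. Its first two derivatives are bounded by a polynomial independent of $L$. Let
$$
\tilde{\mathbf R}=\mathbf R^k+\sqrt\delta\,\boldsymbol\chi,\qquad \Psi_{\hat{\mathbf A}}(\mathbf R)=\mathbf R-\hat{\mathbf A}\,\mathbf m(\mathbf Y,\mathbf R)+\mathbf m(\mathbf Y,\mathbf R)\,b^\top ,
$$
where $\boldsymbol\chi$ has fresh standard Gaussian entries. We will also use a regularization parameter $\kappa>0$.

Write $o_*(1)$ for a quantity that vanishes under the successive limits $N\to\infty$, $L\to\infty$, $k\to\infty$, $\delta\to0$, $\kappa\to0$. By Lemma 3, $N^{-1}\mathbb E|\Psi_{\hat{\mathbf A}}(\mathbf R^k)-\boldsymbol\zeta|^2$ already vanishes under the first three limits. The empirical averages of functions of $(y_i,\tilde R_i)$ used below equal their $P_Q$-expectations up to $o_*(1)$. They also converge in mean, because the non-linearities are bounded and $\|\mathbf A\|$ has bounded moments.

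### B.3 The change of variables

Let $\mathcal K$ denote relative entropy with respect to the product of $\gamma^{\otimes N}$ for $\mathbf Y$, GOE for $\hat{\mathbf A}$, and Lebesgue measure for any other variable. Expand $h(\boldsymbol\zeta,\tilde{\mathbf R}\mid\mathbf Y,\hat{\mathbf A})$ in both orders, and use $h(\tilde{\mathbf R}\mid\mathbf Y,\hat{\mathbf A},\boldsymbol\zeta)\ge h(\sqrt\delta\boldsymbol\chi)$. This gives
$$
NF_N^\eta\ \ge\ \Big[\mathcal K(\mathbf Y,\hat{\mathbf A},\tilde{\mathbf R})-\mathbb E\log\mathsf N_{\eta I}(\boldsymbol\zeta)\Big]-\Big[h(\boldsymbol\zeta\mid\mathbf Y,\hat{\mathbf A},\tilde{\mathbf R})-h(\sqrt\delta\boldsymbol\chi)\Big]. \tag{11}
$$

**Lemma 4.** *The first bracket in (11) is at least $N\big(\Phi(Q)+\frac12\operatorname{Tr}b^2-o_*(1)\big)$.*

**Lemma 5.** *The second bracket in (11) is at most $N\big(\frac12\operatorname{Tr}b^2+o_*(1)\big)$.*

These lemmas and (9) give $\liminf F_N\ge\Phi(Q_*)-c\eta$. Letting $\eta\to0$ proves the lower bound.

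*Proof of Lemma 4.* Let $\mathbf A^\circ$ be an independent GOE matrix. The function
$$
\prod_i\mathcal Z_Q(y_i,R_i)\,\mathsf N_Q(R_i)\cdot\frac{\mathsf N_{\eta I}(\Psi_{\hat{\mathbf A}}(\mathbf R))}{\mathbb E_{\mathbf A^\circ}\mathsf N_{\eta I}(\Psi_{\mathbf A^\circ}(\mathbf R))} \tag{12}
$$
is a probability density for the reference measure. By Gibbs' inequality, $\mathcal K(\mathbf Y,\hat{\mathbf A},\tilde{\mathbf R})$ is at least its expected logarithm at $\mathbf R=\tilde{\mathbf R}$. The numerator of the fraction cancels $\mathbb E\log\mathsf N_{\eta I}(\boldsymbol\zeta)$ up to $No_*(1)$. The product contributes $N(\psi(Q)+\mathbb E\log\mathsf N_Q(\omega)+o_*(1))$.

The denominator is the density of a centered Gaussian matrix, evaluated at $\mathbf V=\mathbf R+\mathbf mb^\top$. With $\hat T=\mathbf m^\top\mathbf m/N$, its covariance form is
$$
\mathcal C(\mathbf L)=\operatorname{Tr}\big(\mathbf L(\hat T+\eta I)\mathbf L^\top\big)+\tfrac1N\operatorname{Tr}\big((\mathbf m^\top\mathbf L)^2\big).
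$$
The second term has bounded rank and norm, and $\mathcal C\succeq\eta I$. For every $\mathbf L$, the logarithm of the denominator is therefore at most
$$
-\tfrac N2\log\det\big(2\pi(\hat T+\eta I)\big)-\langle\mathbf L,\mathbf V\rangle+\tfrac12\mathcal C(\mathbf L)+O(1). \tag{13}
$$
Choose $L_i=Q^{-1}R_i-\frac12Jm_i$. Integration by parts, together with $\nabla\log\mathcal Z_Q=Jm$, gives $\mathbb E[m\omega^\top]=(b+TJ)Q$. Writing $L$ and $V$ for typical rows, we obtain
$$
\begin{aligned}
\mathbb E\,L^\top V&=\mathbb E\,\omega^\top Q^{-1}\omega-\tfrac12\mathbb E\,\omega^\top Jm+\operatorname{Tr}b^2+\tfrac12\operatorname{Tr}(bTJ),\\
\mathbb E\,L^\top QL&=\mathbb E\,\omega^\top Q^{-1}\omega-\mathbb E\,\omega^\top Jm+\tfrac14\operatorname{Tr}(JQJT),\\
\mathbb E\,mL^\top&=b+\tfrac12TJ .
\end{aligned}
$$
Up to $o_*(1)$, the expectation of (13) divided by $N$ is thus
$$
\mathbb E\log\mathsf N_Q(\omega)-\tfrac12\operatorname{Tr}b^2+\tfrac18\operatorname{Tr}(JQJT)+\tfrac18\operatorname{Tr}(JTJT).
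$$
Since $0\preceq T\preceq Q$, the last two terms sum to at most $\frac14\operatorname{Tr}(JQJQ)$. ∎

*Proof of Lemma 5.* Let $\tilde D_i=\nabla m(y_i,\tilde R_i)$, and let $\tilde D$ have their limiting empirical law. It is bounded. Its mean $\tilde b$ and the map $\tilde{\mathcal L}(B)=\mathbb E\tilde DB\tilde D^\top$ are within $o_*(1)$ of $b$ and $\mathcal L$. Define an operator on $\mathbb R^{N\times 2q}$ by
$$
(\mathbf M\boldsymbol\chi)_i=\chi_i-\sum_j\hat A_{ij}\tilde D_j\chi_j+\tilde b\tilde D_i\chi_i .
$$
Taylor expansion at $\tilde{\mathbf R}$ gives
$$
\boldsymbol\zeta-\Psi_{\hat{\mathbf A}}(\tilde{\mathbf R})=-\sqrt\delta\,\mathbf M\boldsymbol\chi+\mathbf E,\qquad \mathbb E|\mathbf E|^2=N\delta\kappa\,o_*(1).
$$
Indeed, the second-order remainder contributes $O(N\delta^2)$, and the TAP residual vanishes before $\delta\to0$.

Bound the conditional entropy of $\boldsymbol\zeta$ by its cross-entropy with the Gaussian law of mean $\Psi_{\hat{\mathbf A}}(\tilde{\mathbf R})$ and covariance $\delta(\mathbf M\mathbf M^\top+\kappa I)$. Since $\mathbf M^\top(\mathbf M\mathbf M^\top+\kappa I)^{-1}\mathbf M\preceq I$, the second bracket in (11) is at most
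$$
\tfrac12\mathbb E\log\det(\mathbf M\mathbf M^\top+\kappa I)+No_*(1). \tag{14}
$$

Condition on the site variables, on $\boldsymbol\chi$, and on the finitely many products used so far. Up to a matrix of bounded rank, $\hat{\mathbf A}$ is then a GOE matrix independent of the $\tilde D_i$. By asymptotic freeness [Voi91], we may compute the limit of (14) by replacing $\hat{\mathbf A}$ with a standard semicircular element free from the entries of $\tilde D$.

We use the Fock model of this element [Shl99]. On $\bigoplus_{n\ge1}(L^2)^{\otimes n}$, let functions act on the first factor. Let $\ell x=1\otimes x$, and let $\Omega=1\in L^2$. The semicircular element is $\ell+\ell^*$. For a function $a$, we have $\ell^*a\ell=\mathbb Ea$ and $\ell^*a\Omega=0$. Let $\operatorname{tr}$ be the state of $\Omega$ tensored with the matrix trace. It is tracial on the algebra generated by $\ell+\ell^*$ and the matrix-valued functions. For $0\le t\le1$,
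$$
M_t:=I-t(\ell+\ell^*)\tilde D+t^2\tilde b\tilde D=(I-t\ell^*\tilde D)(I-t\ell\tilde D).
$$
Both factors are invertible, because
$$
\|(\ell^*\tilde D)^n\|^2=\|\tilde{\mathcal L}^n(I)\|,\qquad \|(\ell\tilde D)^n\|^2\le\|\tilde D\|_\infty^2\,\|(\tilde{\mathcal L}^*)^{n-1}(I)\|,
$$
and $\tilde{\mathcal L}$ has spectral radius less than one. Moreover $M_t^{-1}\Omega=\sum_{n\ge0}(t\ell\tilde D)^n\Omega$. It follows that
$$
\frac d{dt}\operatorname{tr}\log|M_t|=\operatorname{Re}\operatorname{tr}(\dot M_tM_t^{-1})=-t\operatorname{Tr}\tilde b^2+2t\operatorname{Tr}\tilde b^2=t\operatorname{Tr}\tilde b^2,
$$
and that $\operatorname{tr}|M_1^{-1}|^2=\sum_n\operatorname{Tr}\tilde{\mathcal L}^n(I)$. This sum stays bounded under our limits. Therefore
$$
\tfrac12\operatorname{tr}\log(M_1M_1^*+\kappa)\le\operatorname{tr}\log|M_1|+\tfrac\kappa2\operatorname{tr}|M_1^{-1}|^2=\tfrac12\operatorname{Tr}b^2+o_*(1).\qquad∎
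$$

## C Proof of the upper bound in Theorem 1

### C.1 Proof outline and intermediate lemmas

Let $\mathbf A^\circ$ be an independent GOE matrix, and let the $\tilde w_j$ be independent standard Gaussian vectors. For $n\le N$, $\theta\in[0,1]$ and $\varepsilon\in[0,N^{-1/2}]$, the partial data $\mathsf D(n,\theta,\varepsilon)$ consist of
$$
y_j,\qquad \tilde y_j=\sqrt\varepsilon\,W_j+\tilde w_j,\qquad B_{jk}=\sqrt\theta\,\hat A_{jk}+\sqrt{1-\theta}\,A^\circ_{jk}\qquad(j,k\le n).
$$
Let $\mathbb F(n,\theta,\varepsilon)$ be their relative entropy with respect to the product law in which $y_j\sim\gamma$, $\tilde y_j$ is standard Gaussian and $\mathbf B$ is a block of a $\mathrm{GOE}(N)$ matrix. Then $NF_N=\mathbb F(N,1,0)$. Changing $\varepsilon$ changes $\mathbb F$ by $O(\sqrt N)$.

Put $\lambda=\theta n/N$. The first lemma shows that the unobserved sites matter only through $\lambda$.

**Lemma 6.** *There are numbers $\mathbb G_n(\lambda)$, independent of $N$, such that $\mathbb F(n,\theta,0)=\mathbb G_n(\lambda)+o(N)$ when $\lambda$ is fixed and $n/N\to\alpha>0$.*

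Define
$$
\Delta=\mathbb F(n+1,\theta,\varepsilon)-\mathbb F(n,\theta,\varepsilon),\qquad \mathsf d=N^{-2}\,\mathbb E\big|\operatorname{Cov}\big((W_j)_{j\le n}\mid\mathsf D\big)\big|^2 .
$$
For $\frac12<\lambda_0<1$, let $\bar\Phi(\lambda_0)$ be the supremum of
$$
\psi(Q)-\frac1{4\lambda}\operatorname{Tr}(JQJQ)
$$
over $\lambda\in[\lambda_0,1]$ and $0\preceq Q\preceq\Sigma$ with $Q=\lambda\mathcal T(Q)$. By compactness, $\lim_{\lambda_0\to1}\bar\Phi(\lambda_0)\le\Phi^*$.

**Lemma 7.** *We have $0\le\Delta\le c$ and $0\le\partial_\theta\mathbb F\le cN$. Along any sequence of parameters with $\lambda\ge\lambda_0$ and $\mathsf d\to0$,*
$$
\limsup\Big(\Delta-\frac\theta n\,\partial_\theta\mathbb F\Big)\le\bar\Phi(\lambda_0).
$$

*Proof of the upper bound.* The derivative of the MMSE in a Gaussian channel is
$$
\partial_\varepsilon\,\mathbb E\operatorname{Tr}\operatorname{Cov}\big((W_j)_{j\le n}\mid\mathsf D\big)=-N^2\mathsf d.
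$$
So the average of $\mathsf d$ over $\varepsilon\in[0,N^{-1/2}]$ is $O(N^{-1/2})$, uniformly in $n$ and $\theta$.

Fix $\tau\in(\lambda_0,1)$ and a smooth probability density $\beta$ supported in $(\lambda_0,\tau)$. For $\tau N\le n\le N$, let $\mathcal G(n)$ be the average over $\varepsilon$ of $\int\beta(\lambda)\,\mathbb F(n,\lambda N/n,\varepsilon)\,d\lambda$. Change variables from $\lambda$ to $\theta$. The smoothness of $\beta$ and the bounds of Lemma 7 give
$$
\mathcal G(n+1)-\mathcal G(n)=\operatorname{avg}_\varepsilon\int\beta(\lambda)\Big(\Delta-\frac\theta n\partial_\theta\mathbb F\Big)\Big|_{\theta=\lambda N/n}d\lambda+O(N^{-1}).
$$
By Lemma 7, this is at most $\bar\Phi(\lambda_0)+o(1)$, uniformly in $n$.

Sum over $n$ and apply Lemma 6 at both ends. The bounded sequence $a_N=N^{-1}\int\beta\,\mathbb G_N$ satisfies
$$
a_N\le\tau a_{\lceil\tau N\rceil}+(1-\tau)\bar\Phi(\lambda_0)+o(1).
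$$
Hence $\limsup a_N\le\bar\Phi(\lambda_0)$. Lemmas 6 and 7 also give $F_N\le a_N+c(1-\lambda_0)+o(1)$. Let $\lambda_0\to1$. ∎

### C.2 Proof of intermediate lemmas

*Proof of Lemma 6.* Let $\mathbf B^0$ be the leading $n\times n$ block of $\sqrt{N/n}\,(\sqrt\theta\mathbf A+\sqrt{1-\theta}\mathbf A^\circ)$. It has law $\mathrm{GOE}(n)$. For $j\le n$, define the innovations
$$
\nu_j=Z_j-\sqrt\lambda\,(\mathbf B^0\mathbf X_{\le n})_j-(1-\lambda)\Theta X_j .
$$
Given $(\mathbf B^0,\mathbf u_{\le n})$, the map $\mathbf Z_{\le n}\mapsto\boldsymbol\nu$ is triangular with unit Jacobian. Its inverse has Lipschitz constant at most $c(1+\|\mathbf B^0\|)^q$. The data are equivalent to $\mathbf Y_{\le n}$ and
$$
\bar{\mathbf B}=\mathbf B^0+\tfrac{\sqrt\lambda}{n}\,\mathbf X_{\le n}\Lambda\mathbf X_{\le n}^\top .
$$
They are thus a function of $(\mathbf B^0,\mathbf u_{\le n},\boldsymbol\nu,\mathbf w_{\le n})$, and this function depends only on $n$ and $\lambda$.

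Let $\varrho$ be the density of the data, relative to the reference law, when the $\nu_j$ are replaced by independent $\mathbf N(0,S_\lambda)$ vectors, where $S_\lambda=(1-\lambda)C+\sigma^2I$. Let $\mathbb G_n(\lambda)$ be the corresponding relative entropy. We claim that
$$
\mathbb E\,\mathrm{KL}\big(\mathrm{Law}(\boldsymbol\nu\mid\mathbf B^0,\mathbf u_{\le n})\,\big\|\,\mathbf N(0,S_\lambda)^{\otimes n}\big)=o(N). \tag{15}
$$

First compute the covariance. Apply SE with the indicator of $j\le n$ as an extra site variable; by exchangeability, it can be made i.i.d. after changing $o(N)$ sites. A typical innovation is $G+\sigma\xi-\theta G_1-G_2$. Here $\operatorname{Cov}G_1=\operatorname{Cov}(G,G_1)=\alpha C$, and $G_2$ is independent with covariance $\theta(1-\theta)\alpha C$. The total covariance is $S_\lambda$.

Next bound the entropy:
$$
h(\boldsymbol\nu\mid\mathbf B^0,\mathbf u_{\le n})\ge\sum_t h(\mathbf z^t_{\le n}\mid\mathbf z^1,\dots,\mathbf z^{t-1},\mathbf B^0,\mathbf u).
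$$
The matrix $\mathbf A^{\rm hid}=\mathbf A-\sqrt\lambda\,\mathbf B^0$, with $\mathbf B^0$ padded by zeros, is Gaussian and independent of $\mathbf B^0$. Each conditional law on the right is Gaussian, and its covariance can be computed with $\mathbf x^1,\dots,\mathbf x^t$ held fixed. For fixed $\mathbf X$, the covariance of $\mathbf A^{\rm hid}\mathbf X+\sigma\boldsymbol\xi$ is block diagonal over sites, up to an operator of bounded rank and norm. For $j\le n$, its block is
$$
\sigma^2I+\frac{1-\theta}N\sum_{k\le n}X_kX_k^\top+\frac1N\sum_{k>n}X_kX_k^\top\longrightarrow S_\lambda .
$$
Multiplying the successive Schur complements shows that the sum of entropies is $\frac n2\log\det(2\pi\mathrm e\,S_\lambda)+o(N)$. Together with the covariance, this proves (15).

By data processing, $\mathbb F(n,\theta,0)=\mathbb E\log\varrho(\mathbf Y_{\le n},\bar{\mathbf B})+o(N)$. Talagrand's inequality [Tal96] states that $W_2^2\le2\|S_\lambda\|\,\mathrm{KL}$ for the Gaussian target in (15). The two models can therefore be coupled so that their outputs differ by $o(\sqrt N)$, and their matrices by $o(1)$ in operator norm, in probability.

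Finally, $|\nabla_{\mathbf Y}\log\varrho|\le c\sqrt n$. The derivative of $\log\varrho$ in a direction of $\bar{\mathbf B}$ with unit operator norm is at most
$$
c\sqrt n\,\big(\sqrt n+\mathbb E_\varrho\big[|\boldsymbol\nu|\,\big|\,\text{data}\big]\big)\le cn\big(1+\|\bar{\mathbf B}\|+|\mathbf Y|/\sqrt n\big).
$$
The last inequality holds for all data. Indeed, $|\boldsymbol\nu-\mathbf Z|\le c\sqrt n(1+\|\bar{\mathbf B}\|)$, and the posterior density is the Gaussian density of $\boldsymbol\nu$ times a factor $\exp O(n+n\|\bar{\mathbf B}\|+\sqrt n|\mathbf Y|)$. All the normalized quantities involved have bounded moments. So $\mathbb E\log\varrho$ differs by $o(N)$ between the two models. ∎

*Proof of Lemma 7.* We compute the derivative in $\theta$, then the increment in $n$, and then show that the overlap is a fixed point.

*Step 1: the derivative in $\theta$.* Given $\mathbf A$ and $\mathbf u$, the density of $\mathbf Z$ is $\prod_j\mathsf N_{\sigma^2I}(Z_j-(\mathbf A\mathbf X)_j)$. Relative to GOE, the derivative of the joint log-density with respect to $\hat A_{jk}$, $j<k$, is therefore
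$$
X_j^\top\Xi_k+\Xi_j^\top X_k+X_j^\top\Lambda X_k=W_j^\top JW_k .
$$
The observations $\tilde y$ add a term of order $\sqrt\varepsilon$ in $L^2$, and the diagonal is negligible. De Bruijn's identity gives
$$
\partial_\theta\mathbb F=\frac1{4N}\sum_{j,k\le n}\mathbb E\Big(\mathbb E[W_j^\top JW_k\mid\mathsf D]\Big)^2+o(N).
$$
This proves the upper bound on $\partial_\theta\mathbb F$. The derivative is non-negative by data processing.

Let $\bar W_j=\mathbb E[W_j\mid\mathsf D]$ and $\hat Q=\frac\theta N\sum_{j\le n}\bar W_j\bar W_j^\top$. Let $W^1,W^2$ be independent posterior samples. If $\mathsf d\to0$, then
$$
\frac\theta N\sum_{j\le n}W_j^1(W_j^2)^\top-\hat Q\to0\quad\text{in }L^2, \tag{16}
$$
and hence
$$
\frac\theta n\,\partial_\theta\mathbb F=\frac1{4\lambda}\,\mathbb E\operatorname{Tr}(J\hat QJ\hat Q)+o(1). \tag{17}
$$
By Jensen's inequality and SE, $\hat Q$ is within $o(1)$ of $\{0\preceq Q\preceq\Sigma\}$. We replace it by the nearest point of this set when it is the argument of a single-site function.

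*Step 2: adding a site.* Let $*=n+1$. Under a law $\mathbb P^0$, run the model on the other $N-1$ sites with row and column $*$ deleted. Independently, draw the row $\hat A_{*\cdot}$ and $(y_*,\tilde y_*)$ from their reference laws. In this step and the next, $W_j$ refers to the model without site $*$. Put
$$
\mathsf h=\sum_{j\ne*}\hat A_{*j}W_j,\qquad a_j=\hat A_{*j}-\tfrac1NX_j^\top\Lambda X_* .
$$
The density of the true law with respect to $\mathbb P^0\otimes P_U(du_*)\,dz_*$ is the product of $p(y_*\mid u_*,z_*)$ and the following factors:

- for the new row, $\exp\big(X_*^\top\Lambda\mathsf h'-\frac1{2N}|\mathbf X\Lambda X_*|^2\big)$;
- for the effect of site $*$ on the other sites, $\exp\big(\sum_ja_jX_*^\top\Xi_j-\frac{|X_*|^2}{2\sigma^2}\sum_ja_j^2\big)$;
- for the new site, $\mathsf N_{\sigma^2I}\big(z_*-\sum_ja_jX_j\big)$;
- corrections from the diagonal entry and from the $\tilde y$, which tend to one.

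We have $N^{-1}\sum_jW_jW_j^\top\to\Sigma$ and $\sum_ja_j^2\to1$. With these substitutions, the product is exactly the integrand of (6) at $Q=\Sigma$ and $\omega=\mathsf h$. Its integral $\mathsf L$ over $(u_*,z_*)$ thus satisfies
$$
\mathsf L-\mathcal Z_\Sigma(y_*,\mathsf h)\to0\quad\text{in }L^2(\mathbb P^0).
$$
Here every fixed moment of $\mathsf L$ is bounded, because $X_*$ and $g$ are bounded and $N^{-1}\sum_j|W_j|^2$ has bounded exponential moments.

Averaging over the new row and outputs gives $1+o(1)$, by (8). So the variables of the other sites have the same law under $\mathbb P$ and $\mathbb P^0$, up to $o(1)$ in total variation. We may therefore compute $\bar W_j$, $\hat Q$ and (16) under $\mathbb P^0$.

Let $\bar{\mathsf L}$ be the conditional expectation of $\mathsf L$ under $\mathbb P^0$, given $\mathsf D(n+1,\theta,\varepsilon)$. Let $\omega=\sqrt\theta\sum_{j\le n}B_{*j}\bar W_j$. Take two conditionally independent copies of the unobserved variables. Given $\mathsf D(n,\theta,\varepsilon)$, $W^1$ and $W^2$, the triple $(\mathsf h^1,\mathsf h^2,\omega)$ is centered Gaussian. By (16), its covariance is
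$$
\begin{pmatrix}\Sigma&\hat Q&\hat Q\\\hat Q&\Sigma&\hat Q\\\hat Q&\hat Q&\hat Q\end{pmatrix}+o(1).
$$
Expanding the square and using (8), we get
$$
\mathbb E^0\big(\bar{\mathsf L}-\mathcal Z_{\hat Q}(y_*,\omega)\big)^2\to0. \tag{18}
$$
The chain rule for relative entropy gives $0\le\Delta\le\mathbb E^0\,\bar{\mathsf L}\log\bar{\mathsf L}$. This is bounded for all parameters. When $\mathsf d\to0$, (18) yields
$$
\Delta\le\mathbb E\,\psi(\hat Q)+o(1). \tag{19}
$$

*Step 3: the fixed-point equation.* Insert the factor $W_*$ in the integral defining $\mathsf L$. This replaces $\mathcal Z_\Sigma$ by $J^{-1}\nabla\mathcal Z_\Sigma$. The argument for (18) then shows that the posterior mean of $W_*$ is $m_{\hat Q}(y_*,\omega)+o(1)$. Under the true law, $(y_*,\omega)$ has asymptotically the conditional law $P_{\hat Q}$.

Let $\hat Q^+$ be the analogue of $\hat Q$ for the data of $n+1$ sites. A pair of samples from the new posterior has density $\mathsf L^1\mathsf L^2/\bar{\mathsf L}^2$ relative to a pair from the old one. By (16), $\hat Q^+-\hat Q\to0$ in probability.

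The first $n+1$ sites are exchangeable. So for every bounded continuous matrix-valued function $\varphi$,
$$
\mathbb E\langle\varphi(\hat Q),\hat Q\rangle=\lambda\,\mathbb E\big\langle\varphi(\hat Q),m_{\hat Q}m_{\hat Q}^\top\big\rangle+o(1)=\lambda\,\mathbb E\langle\varphi(\hat Q),\mathcal T(\hat Q)\rangle+o(1).
$$
Pass to a subsequence along which $\lambda$ converges, and choose $\varphi(Q)=Q-\lambda\mathcal T(Q)$. Then $\hat Q-\lambda\mathcal T(\hat Q)\to0$ in probability. Subtracting (17) from (19) proves the lemma. ∎

## D Remaining proofs

*Proof of Theorem 1(b).* Index all quantities by $s$. Each $F_N(s)$ is convex, and the I-MMSE identity gives
$$
F_N'(s)=\frac1{2N}\sum_i\mathbb E\big|\mathbb E[\phi(u_i,Z_i)\mid\mathbf Y,\hat{\mathbf A}]\big|^2 .
$$
The limit $\Phi^*(s)$ is convex. Outside a countable set it is differentiable, and $F_N'(s)$ converges to its derivative.

Let $Q$ be a maximizer at such an $s$. Observing $\phi$ more accurately increases $\mathcal T$, so $\mathcal T_{s'}(Q)$ is comparable with $Q$ for every $s'$. By Lemma 2, $\Phi^*(s')\ge\Phi_{s'}(Q)$, with equality at $s'=s$. The derivative of $\Phi^*$ therefore equals
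$$
\partial_s\Phi_s(Q)=\tfrac12\mathbb E\big|\mathbb E[\phi\mid Y,\omega]\big|^2 .
$$
The empirical second moment of $\phi$ converges by SE, and the claim follows. ∎

*Proof of Corollary 3.* We use the following estimate from [PW16]. Let two random vectors in $\mathbb R^{Np}$ each be the sum of a signal and independent standard Gaussian noise, with second moments at most $M^2\ge Np$. Then their entropies differ by at most $cM$ times their $W_2$ distance.

Apply this conditionally on $\mathbf A$ and the labels. It suffices to approximate the output, with arbitrarily small limiting mean-square error per site, by an iteration satisfying (A1)–(A2) and sharing $(\mathbf A,\mathbf u,\mathbf w)$. We do so in three steps.

1. Approximate each $\varphi_t$ uniformly on $[-c,c]$ by a polynomial, where $\|\mathbf A_t\|\le c$ except with exponentially small probability. A product with this polynomial of $\mathbf A_t$ is computed by finitely many products with $\mathbf A$ and label masks.
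2. Smooth the non-linearities and truncate them at a large level, keeping their Lipschitz constants bounded. The truncation error vanishes as the level grows, by the $W_2$ convergence in SE.
3. If $\sigma=0$, or for the products introduced in the first step, add a small noise $\sigma'>0$. If the original noise is larger than $\sigma'$, its remainder is included in $u_i$ and added inside the non-linearities.

In each step, errors propagate with a constant depending only on the iteration being approximated and on $\|\mathbf A\|$. Theorem 1 applies to the final iteration. ∎
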